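# Outerplanar graphs and trees have straight-line drawings of linear area

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $n$-vertex outerplanar graph has a planar straight-line drawing on an $O(\sqrt n)\times O(\sqrt n)$ grid. The drawing preserves any prescribed outerplanar embedding, and there is no restriction on degrees. In particular, every tree has an order-preserving straight-line grid drawing of area $O(n)$. Linear area is also achieved for every aspect ratio up to $n^{1-o(1)}$.

## 1. Introduction

A *grid drawing* of a graph places the vertices at distinct points of $\mathbb Z^2$ and draws the edges as non-crossing straight segments. Its *area* is the number of grid points in its bounding box, so an $n$-vertex graph needs area at least $n$. Determining the worst-case area of trees and of outerplanar graphs is a long-standing problem; see the survey [6]. Logarithms are to base 2.

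For outerplanar graphs, Di Battista and Frati [5] gave the first subquadratic bound, $O(n^{1.48})$. Frati [7] proved $O(\Delta n\log n)$ for maximum degree $\Delta$. Frati, Patrignani and Roselli [9] obtained the best previous general bound (see [1] for a recent account). They asked whether width and height can both be sublinear. For trees, Chan [3] was the first to improve on the classical $O(n\log n)$ bound. The best previous bounds are as follows.

| Class | Best previous area | This paper |
|---|---|---|
| Outerplanar graphs | $O(n\,2^{\sqrt{2\log n}}\sqrt{\log n})$ [9] | $\Theta(n)$ |
| Outerplanar graphs, bends allowed | $O(n\log n)$ [2] | $\Theta(n)$ |
| Trees | $n\,2^{O(\sqrt{\log\log n\,\log\log\log n})}$ [3] | $\Theta(n)$ |
| Trees, order-preserving | $O(n\log n)$ [10] | $\Theta(n)$ |
| Binary trees, order-preserving | $n\,2^{O(\log^* n)}$ [3] | $\Theta(n)$ |

Linear area was known in special cases, such as unordered binary trees [11] and balanced outerplanar graphs [5].

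An *outerplane graph* is a graph with a fixed planar embedding in which every vertex lies on the outer face.

**Theorem.** *There is an absolute constant $C$ with the following property. Let $G$ be an outerplane graph with $n\ge3$ vertices, and let $L_1,L_2$ be integers with*
$$L_1L_2\ge Cn,\qquad \min(L_1,L_2)\ge 2^{C\sqrt{\log n\,\log\log n}}.$$
*Then $G$ has an embedding-preserving planar straight-line drawing with vertices in $\{0,\dots,L_1\}\times\{0,\dots,L_2\}$.*

Taking $L_1=L_2=\Theta(\sqrt n)$ gives every entry in the last column and answers the question of [9] optimally. The theorem does not extend to series-parallel graphs, which can require area $\Omega(n2^{\sqrt{\log n}})$ [8].

### Outline

We draw parts of the graph in convex regions of arbitrary shape. We track two quantities: the area available per face, and the lattice width, which measures how far a region is from being covered by a few parallel lattice lines.

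The main operation cuts a region into many thin sectors. Each sector keeps almost its proportional share of the area. A sector can have small lattice width only if it runs along the thin direction of its parent. By avoiding this direction, we make the loss of lattice width independent of the number of sectors (Section 4).

Radial cuts cannot break up one kind of part, which we call a block. Section 5 handles blocks by a separate construction. Section 6 iterates the two operations with summable losses of area.

Several ingredients have precedents. Splitting convex regions to draw outerplanar graphs goes back to Gritzmann, Mohar, Pach and Pollack [12], for point sets in general position. Chan [3] used lattice geometry inside thin sectors to draw trees. Lemma 4 uses the unbalanced tree separator of [4], and our strips are related to the spines and switches of [9]. The only substantial result we use without proof is the planar flatness theorem.

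## 2. Lattice width

Write $|K|$ for the area of a convex polygon $K$. For a point $p$ and a segment $J$, write $pJ$ for their convex hull. Define
$$\operatorname{wd}_\xi(K)=\max_{x,y\in K}\xi\cdot(x-y),\qquad \operatorname{lw}(K)=\min_{\xi\in\mathbb Z^2\setminus\{0\}}\operatorname{wd}_\xi(K).$$
The *lattice width* $\operatorname{lw}$ is translation invariant, is monotone under inclusion, and scales linearly.

**Flatness theorem** (Hurkens [13]). *A planar convex body with no lattice point in its interior has lattice width at most $1+2/\sqrt3<3$.*

**Lemma 1.** *Let $T$ be a triangle.*

*(a) If $T'\subseteq T$ is a triangle, then $\operatorname{wd}_\xi(T')\ge \operatorname{wd}_\xi(T)\,|T'|/|T|$ for every $\xi$. Hence $\operatorname{lw}(T')\ge\operatorname{lw}(T)\,|T'|/|T|$.*

*(b) If $\xi$ attains $\operatorname{lw}(T)$ and $\xi'\in\mathbb Z^2$ is linearly independent of $\xi$, then $\operatorname{wd}_{\xi'}(T)\ge\sqrt{|T|}$.*

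*(c) Let $p\in\mathbb Z^2$, let $J$ be a segment, and suppose $\operatorname{lw}(pJ)\ge6/\eta$. Then there are a point $M$ in the relative interior of $J$ and a number $\sigma\in(0,\eta/2)$ such that $\sigma(M-p)\in\mathbb Z^2$.*

*Proof.* (a) For a unit vector $\xi$, twice the area of a triangle equals $\operatorname{wd}_\xi$ times the length of its longest chord perpendicular to $\xi$. That chord is no longer in $T'$ than in $T$.

(b) The map $x\mapsto(\xi\cdot x,\xi'\cdot x)$ has nonzero integer determinant. Therefore $|T|\le\operatorname{wd}_\xi(T)\operatorname{wd}_{\xi'}(T)\le\operatorname{wd}_{\xi'}(T)^2$.

(c) Apply the flatness theorem to the triangle $\frac\eta2(pJ-p)$. ∎

A point is *$\varepsilon$-close* to a vertex $P$ of a triangle $T$ if it lies in $P+\varepsilon(T-P)$.

Throughout, $0<\theta\le\theta_0$. Here $\theta_0\le1/100$ is an absolute constant, small enough for the proof of Lemma 8.

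## 3. Pieces and cells

### Pieces

A *piece* is an abstract polygon triangulated by chords, or a bare edge. Its *size* is its number of triangular faces. Some boundary edges are designated as *ports*, and their endpoints are *terminals*. We use the following kinds of piece.

- A **cap** is a piece with one port. It may be a bare edge.
- A **fan** $(x,c,y)$ is a piece with two ports $xc$ and $cy$, where $x\ne y$. The triangulation is arbitrary, so not every face need contain $c$. The fan is *elementary* if $xcy$ is a face. The chords at $c$ divide any fan into a sequence of elementary fans.
- A **strip** $(c_0,\dots,c_{s+1})$ of *length* $s\ge1$ consists of fans $(c_{i-1},c_i,c_{i+1})$, $1\le i\le s$, with consecutive fans glued along their common port. Its ports are $c_0c_1$ and $c_sc_{s+1}$.
- A **ribbon** is a strip whose length is divisible by 8. A **block** is a strip of length 8. Thus a ribbon is a sequence of blocks.

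**Lemma 2.** *Every piece with exactly two ports is a strip.*

*Proof.* List the first port, then the chords separating the two ports in order, then the second port. Consecutive edges in this list are sides of a common face, so they share a vertex, their pivot. Group the sequence of pivots into maximal constant runs, with values $c_1,\dots,c_s$. The edge at which the pivot changes from $c_i$ to $c_{i+1}$ contains both vertices, so it is $c_ic_{i+1}$. These edges cut the piece into the required fans. ∎

### Cells

A *cell* consists of a piece $H$, a convex polygon $R$ called its *region*, and a placement of the terminals at distinct lattice points. The ports must lie in $\partial R$ and meet only at common terminals. The corners of $R$ need not be lattice points.

A *completion* places the remaining vertices at lattice points so that the induced piecewise linear map $H\to\mathbb R^2$ is injective and sends every point outside the ports into the interior of $R$.

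A cell *reduces to* a family of cells if their pieces are parts of $H$ and completions of all of them yield a completion of the original cell.

We obtain reductions by cutting $H$ along edges that are not ports. A cut edge becomes a port of both resulting parts. Cutting along a boundary edge splits off a bare edge.

**Lemma 3.** *Cut $H$ into parts and place the new terminals at lattice points. Suppose that:*

1. *the old and new ports together form a plane straight-line graph;*
2. *every point of a new port is an old terminal or lies in the interior of $R$;*
3. *the parts are made into cells whose regions lie in $R$ and have disjoint interiors.*

*Then the original cell reduces to these cells.*

*Proof.* The interior of a new region meets no other new region. It also meets no port, since each port lies on the boundary of a new region. Hence the union of the completions is injective. Every point outside the old ports is mapped into the interior of $R$. ∎

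A part consisting of one face with three ports and non-collinear vertices is its own region and is already complete. We omit such parts from the resulting family.

### Standard cells

Distinct points are in *convex order* if they are not all collinear and occur in the given cyclic order, in either direction, on the boundary of their convex hull. Collinear triples are allowed.

A *standard cell* has a segment $AB$, its *base*, and at most three *anchors*, which are lattice points off the line $AB$. There are three kinds.

- **Cap cell $[A,u,v,B]$.** The piece is a cap with port $uv$. The four points are in convex order, and the region is their convex hull. The anchors are $u,v$.
- **Fan cell $[A,x,c,y,B]$.** The piece is a fan $(x,c,y)$, with $x,c,y$ not collinear. The five points are in convex order, and the region is their convex hull. The anchors are $x,c,y$.
- **Ribbon cell $[A,o,B]$.** The piece is a ribbon $(c_0,\dots,c_{s+1})$, and the region is the triangle $oAB$. The only anchor is $o$. The points $o,c_0,c_1$ occur in this order on $oA$, and $o,c_s,c_{s+1}$ occur in this order on $oB$. They are distinct, except that $c_0=o$ is allowed.

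A ribbon cell has *reach at most $\varepsilon$* if its four terminals are $\varepsilon$-close to $o$. Cap and fan cells may be read in either direction.

A standard cell of size $m$ is **$(d,\omega)$-good** if every anchor $t$ satisfies
$$|tAB|\ge dm\qquad\text{and}\qquad\operatorname{lw}(tAB)\ge\omega.$$

## 4. Radial cuts

### Five moves

A *ray move* uses an anchor $p$, a point $M$ in the relative interior of the base, and a lattice vector $z=\sigma(M-p)$ with $0<\sigma<1/2$. There are four ray moves.

**M1.** In a fan cell $[A,x,c,y,B]$, cut along a chord $cw$. Take $p=c$ and place $w$ at $p+z$. This gives the fan cells $[A,x,c,w,M]$ and $[M,w,c,y,B]$.

**M2.** In a cap cell $[A,u,v,B]$, cut along an edge $vw$ with $w\ne u$. Take $p=v$ and place $w$ at $p+z$. This gives the fan cell $[A,u,v,w,M]$ and the cap cell $[M,w,v,B]$. By symmetry, either terminal may play the role of $v$.

**M3.** Let $[A,c_1,c_0,B]$ be a cap cell just produced by M2, with $c_0=v$ and $c_1=w$. Thus $c_1$ lies on $c_0A$. Cut along an edge $c_sc_{s+1}$ such that the part cut off is a ribbon $(c_0,c_1,\dots,c_{s+1})$. Take $p=c_0$ and place $c_s,c_{s+1}$ at $p+z,p+2z$. This gives the ribbon cell $[A,c_0,M]$ and the cap cell $[M,c_{s+1},c_s,B]$.

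**M4.** In a ribbon cell $[A,o,B]$, cut along $c_ic_{i+1}$, where $0<i<s$ and $8\mid i$. Take $p=o$ and place $c_i,c_{i+1}$ at $p+z,p+2z$. This gives the ribbon cells $[A,o,M]$ and $[M,o,B]$.

In each ray move, the open segment $pM$ lies in the interior of the region and separates the two new regions. The new port lies on $pM$. In M1 and M2, the line through an old port supports the region, so it misses the interior point $w$. This gives the non-collinearity required of the new fans. By Lemma 3, each ray move is a reduction.

The fifth move places no vertex.

**M5.** In an elementary fan cell $[A,x,c,y,B]$, cut along $xy$. This gives the face $xcy$ and the cap cell $[A,x,y,B]$.

Here one boundary arc from $x$ to $y$ contains $c$, and the other contains $A$ and $B$. Neither arc is straight, so the open segment $xy$ lies in the interior of the region and Lemma 3 applies.

A *plan* is a sequence of moves specified only combinatorially, without choosing $M$ and $z$. It determines the resulting pieces and the order of their bases along $AB$.

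**Lemma 4.** *Let $k,\tau$ be positive integers, and consider a standard cell of size $m\le k\tau$. There is a plan with fewer than $22k$ ray moves such that:*

- *for a cap or fan cell, every resulting piece has size at most $\tau$;*
- *for a ribbon cell, every resulting piece has size at most $\tau$ or is a block.*

*Proof.* We first show by induction that a cap of size $m>\tau$ needs at most $10(2m/\tau-1)$ ray moves.

For an edge $e$, let $H_e$ be the cap beyond $e$, as seen from the port. Choose $e$ so that $H_e$ is minimal among these caps subject to having size at least $m-\tau$. Write $e=uv$, and let $uvw$ be the face of $H_e$ at $e$. The caps $H_{uw}$ and $H_{vw}$ both have size less than $m-\tau$.

If $e$ is not the port, the part between the port and $e$ has size at most $\tau$. By Lemma 2 it is a strip, say of length $s$. Choose $r\in\{1,\dots,8\}$ with $r\equiv s\pmod 8$. Cut off its first $r$ fans by M2, and the remaining ribbon, if any, by M3.

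Now apply M2 along $vw$, and apply M5 to the elementary fan $(u,v,w)$. We have used at most ten ray moves, and only $H_{uw}$ and $H_{vw}$ can have size greater than $\tau$. Recurse on those that do. According as there are zero, one or two of them, the total number of ray moves is at most
$$10,\qquad 10+10\Big(\frac{2(m-\tau)}\tau-1\Big),\qquad 10+10\Big(\frac{2m}\tau-2\Big).$$
Each is at most $10(2m/\tau-1)$.

Next, view a fan as a sequence of elementary fans, and a ribbon as a sequence of blocks. Starting from singletons, merge adjacent groups as long as some adjacent pair has total size at most $\tau$. Afterwards every adjacent pair has total size greater than $\tau$, so there are fewer than $2k$ groups. Separate them by M1 or M4.

Any group of size greater than $\tau$ is a single elementary fan or a single block. This finishes the ribbon case. For a fan, apply M5 and the cap procedure to each such group. This takes at most $20k$ further ray moves. ∎

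### Carrying out a plan

In the next lemma, the loss in lattice width does not depend on the number of moves.

**Lemma 5.** *Consider a $(d,\omega)$-good standard cell of size $m\ge1$, with reach at most $\theta^5$ if it is a ribbon cell. Suppose that*
$$\omega\ge12N^2\theta^{-6}\qquad\text{and}\qquad dm\ge(N\omega)^2.$$
*Then any plan with fewer than $N$ ray moves can be carried out so that all resulting cells are $\big((1-15\theta)d,\ \theta\omega/2\big)$-good, and all resulting ribbon cells have reach at most $\theta^5$.*

*Proof.* Let $I=AB$, and let $\mu$ be length on $I$, normalized so that $\mu(I)=1$. For each original anchor $t$, put $T_t=tAB$ and $h_t=\operatorname{lw}(T_t)$. Choose a vector $\xi_t$ attaining $h_t$; it is necessarily primitive.

*Unsafe points.* Call $y\in I$ *unsafe for $t$* if $|\xi_t\cdot(y-t)|<\theta h_t$. If such a point exists, then
$$h_t\le|\xi_t\cdot(A-B)|+\theta h_t,$$
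so $|\xi_t\cdot(A-B)|\ge h_t/2$. Hence the points unsafe for $t$ have measure at most $4\theta$. There are at most three anchors, so the set $S$ of points that are unsafe for none of them satisfies $\mu(S)\ge1-12\theta$.

*Dividing the base.* Let $H_1,\dots,H_r$ be the pieces resulting from the plan, in their order along $I$, and let $m_i$ be their sizes. Then $r\le N$ and $\sum m_i\le m$. Divide $I$ into consecutive intervals $I_1,J_1,I_2,\dots,J_{r-1},I_r$ with
$$\mu(I_i\cap S)\ge(1-14\theta)\frac{m_i}m+\frac\theta N,\qquad \mu(J_i\cap S)\ge\frac\theta N.$$
This is possible because the right-hand sides sum to at most $1-12\theta$.

The ray moves correspond bijectively to the indices $i<r$: the move with index $i$ is the one that separates $H_i$ from $H_{i+1}$. We will choose its point $M$ inside $J_i$. Then $J_i$ lies in the base of the cell being cut, and the final base of $H_i$ contains $I_i$.

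*Choosing the rays.* Put $\eta=\theta^5/N$. We maintain the invariant that, after $q$ ray moves, every anchor has the form
$$p=(1-\lambda)t+\lambda x,\qquad x\in I,\quad 0\le\lambda\le q\eta\le\theta^5,\tag{1}$$
for some original anchor $t$. For every interval $J\subseteq I$, this implies
$$pJ\subseteq T_t,\qquad |pJ|=(1-\lambda)\,\mu(J)\,|T_t|.\tag{2}$$
By Lemma 1(a), $\operatorname{lw}(pJ_i)\ge\theta\omega/(2N)\ge6/\eta$. Lemma 1(c) therefore supplies the next move, with $M\in J_i$ and $2\sigma<\eta$.

Every new anchor is $p+z$ or $p+2z$, so (1) is preserved. The inequality $2\sigma<\theta^5$ also gives the claim about reach.

*The resulting cells.* Let $p$ be an anchor of the final cell of $H_i$, written as in (1). It suffices to bound the area and lattice width of $pI_i$. By (2),
$$|pI_i|\ge(1-\theta^5)(1-14\theta)\,dm_i\ge(1-15\theta)\,dm_i.$$

Choose $y\in I_i\cap S$. Then
$$\operatorname{wd}_{\xi_t}(pI_i)\ge|\xi_t\cdot(y-p)|\ge(\theta-\lambda)h_t\ge\theta\omega/2.$$
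The same bound holds for all nonzero integer multiples of $\xi_t$. For every other nonzero $\xi\in\mathbb Z^2$, parts (a) and (b) of Lemma 1 give
$$\operatorname{wd}_\xi(pI_i)\ge\frac\theta{2N}\sqrt{|T_t|}\ge\frac\theta{2N}\sqrt{dm}\ge\theta\omega/2.\qquad∎$$

## 5. Breaking a block

We now reduce a block to cap and fan cells. The reduction loses a fraction $O(\theta)$ of the area and a factor $\theta^{O(1)}$ of the lattice width. It passes through cells with long ports, which we treat first.

Throughout this section, the size $m\ge1$ of the piece is assumed to satisfy
$$\log(m+1)\le1/\theta.\tag{3}$$
This condition is inherited by its parts.

**Lemma 6.** *Consider a cell whose piece is a cap of size $m$ with port $uv$, and whose region is a triangle $T=uvW$. Suppose $|T|\ge dm$ and $\operatorname{lw}(T)\ge\omega\ge6\theta^{-4}$. Then it reduces to $\big((1-5\theta)d,\ \theta^2\omega/2\big)$-good cap cells.*

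*Proof.* We maintain a current cap with port $uv$ in a current triangle $uvW$, and stop when the cap is a bare edge. The symbols $T$ and $m$ always refer to the original cell.

Let $uvw$ be the face at the current port. Name $u$ and $v$ so that the cap beyond $uw$ is at least as large as the cap beyond $wv$. Let $m'$ be the size of the former, and put
$$a=\Big((1-4\theta)\frac{m'}m+\theta^2\Big)|T|.$$
Assume for now that the current triangle has area greater than $a+2\theta^2|T|$. Let $J$ consist of the points $M\in Wv$ with
$$a\le|uWM|\le a+\theta^2|T|.$$
Then $\operatorname{lw}(uJ)\ge\theta^2\omega\ge6/\theta^2$. By Lemma 1(c), we can place $w$ at a lattice point $u+\sigma(M-u)$, with $M\in J$ and $0<\sigma<\theta^2$.

The current triangle is tiled by $uWM$, the face $uvw$, and $wvM$. The larger cap receives the cap cell $[W,u,w,M]$. We continue with the smaller cap in the triangle $wvM$. This is a reduction by Lemma 3.

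Each step decreases the current area by at most $a+2\theta^2|T|$. Each step also at least halves the quantity "current size plus one", so by (3) there are at most $1/\theta$ steps. The sizes $m'$ sum to at most $m$. Hence the numbers $a+2\theta^2|T|$ sum to at most $(1-\theta)|T|$, which justifies the assumption at every step.

Both anchor triangles $uWM$ and $wWM$ lie in $T$ and have area at least $(1-\theta^2)a$. This is at least $(1-5\theta)dm'$ and at least $\theta^2|T|/2$. Lemma 1(a) finishes the proof. ∎

Given $m_1+m_2\le m$, a *balanced division* of a segment is a division into consecutive intervals $I_1,J,I_2$ whose relative lengths are at least
$$(1-3\theta)\frac{m_1}m+\theta,\qquad\theta,\qquad(1-3\theta)\frac{m_2}m+\theta.$$

**Lemma 7.** *Consider a cell whose piece is a fan $(x,c,y)$ of size $m$, with $x,c,y$ not collinear. Suppose $W,x,c,y$ are in convex order and the region is their convex hull. Suppose also that both triangles $xyW$ and $cyW$ have area at least $dm$ and lattice width at least $\omega\ge12\theta^{-5}$. Then the cell reduces to $\big((1-9\theta)d,\ \theta^3\omega/4\big)$-good cap and fan cells.*

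*Proof.* If the fan is elementary, cut off the face $xcy$ and apply Lemma 6 in $xyW$. Here and below, a bare edge needs no further treatment.

Otherwise let $cyw$ be the face at $cy$. Let $m_1$ be the size of the fan $(x,c,w)$, and let $m_2$ be the size of the cap beyond $wy$. Take a balanced division of $Wy$, starting at $W$.

Since $\operatorname{lw}(cJ)\ge\theta\omega\ge6/\theta$, we can place $w$ at a lattice point $c+\sigma(M-c)$, with $M\in J$ and $0<\sigma<\theta$. The region is tiled by the fan cell $[W,x,c,w,M]$, the face $cwy$, and the triangle $wyM$. Lemma 3 applies.

Each of the triangles $xWM$, $cWM$, $wWM$, $wyM$ lies in $xyW$ or in $cyW$. It occupies a fraction at least
$$(1-\theta)\Big((1-3\theta)\frac{m_i}m+\theta\Big)$$
of that triangle, where $i=1$ for the first three and $i=2$ for the last. So it has area at least $(1-4\theta)dm_i$ and lattice width at least $\theta\omega/2$. Now apply Lemma 6 in $wyM$. ∎

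The next lemma routes a strip of four fans between two corners of a triangle. It gives each fan nearly its proportional share of the area.

**Lemma 8.** *Consider a cell whose piece is a strip $(c_0,\dots,c_5)$ of size $m$, and whose region is a triangle $T=PQZ$. Suppose that:*

- *$c_0,c_4,c_5,Z,c_1$ occur in this cyclic order on $\partial T$;*
- *$c_0,c_1$ are $\theta^5$-close to $P$, and $c_4,c_5$ are $\theta^5$-close to $Q$;*
- *$|T|\ge dm$ and $\operatorname{lw}(T)\ge\omega\ge24\theta^{-6}$.*

*Then the cell reduces to $\big((1-13\theta)d,\ \theta^4\omega/8\big)$-good cap and fan cells.*

*Proof.* Use affine coordinates in which $P=(0,0)$, $Q=(1,0)$ and $Z=(0,1)$. Distances and orientations refer to these coordinates, while lattice points and lattice widths refer to the original lattice. All implied constants are absolute.

The convex pentagon $\Pi=(c_0,c_4,c_5,Z,c_1)$ is counterclockwise. Let $m_i$ be the size of the fan $(c_{i-1},c_i,c_{i+1})$, and put
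$$f_i=(1-4\theta)\frac{m_i}m+\theta\qquad(1\le i\le4).$$
Then $f_i\ge\theta$ and $\sum f_i=1$. Define
$$X=(f_2,\ f_1+f_3),\qquad D=X-(\theta/2,\,0),$$
$$g=\frac{f_1}{f_1+f_3},\qquad Y=c_0+g(c_4-c_0).$$
Thus $g\ge\theta$ and $Y=Y_0+O(\theta^5)$, where $Y_0=(g,0)$.

By the flatness theorem, every translate of $\theta^5T$ contains a lattice point. We can therefore choose lattice points
$$c_3=X+O(\theta^5),\qquad c_2=X-\theta^2D+O(\theta^5).$$
All barycentric coordinates of $X$ in $T$ are at least $\theta$. For small $\theta$, both $c_2$ and $c_3$ thus lie in the interior of the triangle $c_0c_4Z$, and hence in the interior of $\Pi$.

Assign to the $i$-th fan the following quadrilateral $R_i$.

| $i$ | $R_i=(c,x,W,y)$ | Nearby triangle |
|---|---|---|
| 1 | $(c_1,c_0,Y,c_2)$ | $PY_0X$ |
| 2 | $(c_2,c_3,Z,c_1)$ | $XZP$ |
| 3 | $(c_3,c_2,Y,c_4)$ | $XY_0Q$ |
| 4 | $(c_4,c_5,Z,c_3)$ | $QZX$ |

The nearby triangle in row $i$ is counterclockwise and has area exactly $f_i|T|$. The triangles $cWy$ and $xWy$ differ from it by $O(\theta^2)$ at each vertex. For small $\theta$, both are therefore counterclockwise, with area at least
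$$\Big((1-4\theta)\frac{m_i}m+\frac\theta2\Big)|T|.\tag{4}$$

*Claim: in every row, $y$ is strictly left and $W$ is weakly left of the directed line from $c$ to $x$.*

In rows 1 and 4, the directed segment $cx$ is a counterclockwise side of $\Pi$. The claim holds because $W\in\Pi$ and $y$ is interior to $\Pi$.

For rows 2 and 3, compute
$$\det(D,P-X)=\tfrac\theta2(f_1+f_3)\ge\theta^2,$$
$$\det(D,Z-X)=f_2-\tfrac\theta2+\tfrac\theta2(f_1+f_3)\ge\theta^2,$$
$$\det\big(D,(b,0)-X\big)=-(f_1+f_3)\big(b-\tfrac\theta2\big)\le-\theta^2\qquad\text{for } b\in\{g,1\}.$$
We have $(c_3-c_2)/\theta^2=D+O(\theta^3)$. Also, the points $c_3,c_1,Y,c_4$ are within $O(\theta^5)$ of $X,P,Y_0,Q$, respectively. Making these substitutions changes each determinant by $O(\theta^3)$, which preserves its sign.

Hence $c_1$ and $Z$ are strictly left of the directed line from $c_2$ to $c_3$, while $Y$ and $c_4$ are strictly right of it. This proves the claim.

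The triples $cWy$, $xWy$ and $cxy$ are now strictly counterclockwise, and $cxW$ is weakly counterclockwise. So each $R_i$ is a counterclockwise convex quadrilateral, possibly with a straight angle at $x$.

When we add the four oriented boundaries, the segments $c_1c_2$, $c_2c_3$, $c_3c_4$, $c_2Y$ and $c_3Z$ cancel. What remains is the oriented boundary of $\Pi$. By additivity of winding numbers, the $R_i$ tile $\Pi$.

The new ports $c_1c_2$, $c_2c_3$, $c_3c_4$ lie in the interior of $T$, except at $c_1$ and $c_4$. They do not cross, because $c_1$ and $c_4$ are on opposite sides of the line $c_2c_3$. Lemma 3 applies.

By (4) and Lemma 1(a), each of the four cells satisfies the hypotheses of Lemma 7 with parameters $(1-4\theta)d$ and $\theta\omega/2$. Applying that lemma gives the result. ∎

**Lemma 9.** *Consider a $(d,\omega)$-good ribbon cell $[A,o,B]$ whose piece is a block of size $m$. Suppose that its reach is at most $\theta^5$ and that $\omega\ge24\theta^{-7}$. Then it reduces to $\big((1-16\theta)d,\ \theta^5\omega/8\big)$-good cap and fan cells.*

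*Proof.* Cut the block $(c_0,\dots,c_9)$ along $c_4c_5$ into two strips of length four, of sizes $m_1$ and $m_2$. Take a balanced division of $AB$, starting at $A$.

Since $\operatorname{lw}(oJ)\ge\theta\omega\ge6/\theta^5$, there is a lattice vector $z=\sigma(M-o)$ with $M\in J$ and $0<\sigma<\theta^5/2$. Place $c_4,c_5$, in this order, at the last two points of the sequence $o+z,o+2z,\dots$ that lie on the open segment $oM$. Both are $\theta^5$-close to $M$ in each of the triangles $oAM$ and $oMB$.

Assign the two strips as follows.

- The strip $(c_0,\dots,c_5)$ receives the triangle $(P,Q,Z)=(o,M,A)$. The cyclic order on its boundary is $c_0,c_4,c_5,A,c_1$.
- The strip $(c_4,\dots,c_9)$ receives the triangle $(P,Q,Z)=(M,o,B)$. The cyclic order on its boundary is $c_4,c_8,c_9,B,c_5$.

This is a reduction by Lemma 3. The $i$-th triangle has area at least $(1-3\theta)dm_i$ and lattice width at least $\theta\omega$. Apply Lemma 8 to both. ∎

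## 6. Proof of the theorem

Set $n_0=1$. For $j\ge1$, define
$$\theta_j=\frac{\theta_0}{(j+1)^3},\qquad k_j=(j+1)!,\qquad N_j=22k_j,\qquad n_j=k_jn_{j-1},$$
$$\omega_j=\theta_j^{-8}\,\omega_{j-1},\qquad d_j=\frac{d_{j-1}}{1-46\theta_j}.$$
The constants $\omega_0$ and $d_0$ are chosen below. First observe that
$$\log(n_j+1)\le1+j(j+1)^2\le1/\theta_j.\tag{5}$$

We have $\omega_{j-1}\ge\omega_0(j!)^{24}$, while $N_j^2\theta_j^{-7}=O\big((j!)^2(j+1)^{23}\big)$. Fix $\omega_0\ge3$ so large that
$$\omega_{j-1}\ge24N_j^2\theta_j^{-7}\qquad\text{for all }j\ge1.\tag{6}$$

As $j\to\infty$,
$$\log n_{j-1}=\Theta(j^2\log j),\qquad\log(N_j\omega_j)=O(j\log j).\tag{7}$$
We can therefore fix $d_0$ so large that
$$d_0n_{j-1}\ge(N_j\omega_j)^2\qquad\text{for all }j\ge1.\tag{8}$$
Since $\sum\theta_j$ converges, the increasing sequence $d_j$ has a finite limit $d_\infty$.

**Proposition 10.** *Every $(d_j,\omega_j)$-good standard cell of size at most $n_j$ has a completion, provided that it has reach at most $\theta_j^5$ if it is a ribbon cell.*

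*Proof.* We use induction on $j$.

For $j=0$, the piece is a bare edge, a fan with one face, or a cap with one face. The first two are already complete. For the cap, place the third vertex at a lattice point in the interior of the region. Such a point exists by the flatness theorem.

Let $j\ge1$, and write $\theta=\theta_j$. Call a cell *large* if its size exceeds $n_{j-1}$. We perform three stages, using Lemma 4 with $k=k_j$ and $\tau=n_{j-1}$, and Lemma 5 with $N=N_j$.

1. If the cell is a large ribbon cell, apply Lemmas 4 and 5. Every large ribbon that remains is a block.
2. Apply Lemma 9 to every large block. Every large cell that remains is a cap or fan cell.
3. Apply Lemmas 4 and 5 to every large cap or fan cell. No large cell remains.

After the three stages, all cells are good with the following parameters, respectively:
$$\big((1-15\theta)d_j,\ \tfrac12\theta\,\omega_j\big),\qquad\big((1-31\theta)d_j,\ \tfrac1{16}\theta^6\omega_j\big),\qquad\big((1-46\theta)d_j,\ \tfrac1{32}\theta^7\omega_j\big).$$
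Throughout, the first parameter is at least $d_{j-1}\ge d_0$, and the second lies in $[\omega_{j-1},\omega_j]$.

We check the hypotheses of the lemmas. Inequality (6) gives the lower bounds on $\omega$ required in Lemmas 5 and 9. Lemma 5 is applied only to large cells, so (8) gives its hypothesis $dm\ge(N\omega)^2$. Inequality (5) gives condition (3). All ribbon cells that occur have reach at most $\theta_j^5$.

The final cells are $(d_{j-1},\omega_{j-1})$-good and have size at most $n_{j-1}$. The ribbon cells among them have reach at most $\theta_j^5\le\theta_{j-1}^5$. By induction they all have completions, and hence so does the original cell. ∎

**Proof of the theorem.** We first extend $G$ to a triangulated polygon, preserving its embedding. Add a vertex in the outer face adjacent to all vertices, extend the result to a simple plane triangulation, and delete the added vertex. The resulting polygon has $n-2$ triangular faces. Choose any boundary edge $uv$ as its port.

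Let $j$ be the least index with $n_j\ge n$. By (7), $j^2\log j=O(\log n)$, and so
$$\log\omega_j=O\big(\sqrt{\log n\,\log\log n}\big).$$
For a sufficiently large absolute constant $C$, the hypotheses of the theorem therefore imply
$$L_1L_2\ge2d_\infty n,\qquad\min(L_1,L_2)\ge\omega_j.$$

Form the cap cell $[A,u,v,B]$ with
$$u=(0,0),\qquad v=(1,0),\qquad A=(0,L_2),\qquad B=(L_1,L_2).$$
Both anchor triangles have area $L_1L_2/2$. Both also have lattice width at least $\min(L_1,L_2)$. Indeed, an integer vector $\xi$ with nonzero first coordinate gives width at least $L_1$ on the base, and any other nonzero integer vector gives width at least $L_2$.

The cell is thus $(d_j,\omega_j)$-good, and Proposition 10 provides a completion. This is a piecewise linear embedding of the triangulated polygon in $[0,L_1]\times[0,L_2]$, with all vertices at lattice points. It realizes the prescribed embedding or its mirror image. Reflect the rectangle if necessary, and delete the added edges. ∎

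## 7. Remarks

The proof is constructive, but its constants are very large and we have not tried to optimize them.

The theorem does not cover the narrowest grids. Some trees require both sides to be $\Omega(\log n)$, because pathwidth is a lower bound on the number of rows and of columns. We leave open whether the second hypothesis of the theorem can be weakened to $\min(L_1,L_2)\ge C\log n$.

## References

1. M. A. Bekos, G. Da Lozzo, F. Frati, G. Liotta, A. Symvonis. Internally-convex drawings of outerplanar graphs in small area. *Graph Drawing 2025*. arXiv:2508.19913.
2. T. Biedl. Small drawings of outerplanar graphs, series-parallel graphs, and other planar graphs. *Discrete Comput. Geom.* 45 (2011).
3. T. M. Chan. Tree drawings revisited. *Discrete Comput. Geom.* 63 (2020). arXiv:1803.07185.
4. T. M. Chan, M. T. Goodrich, S. R. Kosaraju, R. Tamassia. Optimizing area and aspect ratio in straight-line orthogonal tree drawings. *Comput. Geom.* 23 (2002).
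5. G. Di Battista, F. Frati. Small area drawings of outerplanar graphs. *Algorithmica* 54 (2009).
6. G. Di Battista, F. Frati. A survey on small-area planar graph drawing. arXiv:1410.1006.
7. F. Frati. Straight-line drawings of outerplanar graphs in $O(dn\log n)$ area. *Comput. Geom.* 45 (2012).
8. F. Frati. Lower bounds on the area requirements of series-parallel graphs. *Discrete Math. Theor. Comput. Sci.* 12(5) (2010).
9. F. Frati, M. Patrignani, V. Roselli. LR-drawings of ordered rooted binary trees and near-linear area drawings of outerplanar graphs. *J. Comput. Syst. Sci.* 107 (2020). arXiv:1610.02841.
10. A. Garg, A. Rusu. Area-efficient order-preserving planar straight-line drawings of ordered trees. *Int. J. Comput. Geom. Appl.* 13 (2003).
11. A. Garg, A. Rusu. Straight-line drawings of binary trees with linear area and arbitrary aspect ratio. *J. Graph Algorithms Appl.* 8 (2004).
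12. P. Gritzmann, B. Mohar, J. Pach, R. Pollack. Embedding a planar triangulation with vertices at specified points. *Amer. Math. Monthly* 98 (1991).
13. C. A. J. Hurkens. Blowing up convex sets in the plane. *Linear Algebra Appl.* 134 (1990), 121–128.
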